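\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\DF}{\mathrm{DF}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\title[$K$-stable classes without cscK metrics]{$K$-stable K\"ahler classes on del Pezzo surfaces without cscK metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$K$-stability, cscK metric, del Pezzo surface, valuative stability, Zariski decomposition.}

\begin{document}

\begin{abstract}
We show that every smooth del Pezzo surface of degree $1$ or $2$ has a $K$-stable K\"ahler class that contains no constant scalar curvature K\"ahler metric. So the Yau--Tian--Donaldson conjecture for K\"ahler classes fails on K\"ahler--Einstein Fano surfaces. On the same surfaces we find $K$-unstable ample line bundles that are uniformly valuatively stable. Both results come from an exact computation of the stability threshold on an open subset of the K\"ahler cone.
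\end{abstract}

\maketitle

We work over the field of complex numbers.

\section{Introduction}
\label{section:intro}

The search for constant scalar curvature K\"ahler (cscK) metrics has been guided by the following statement. Here $K$-stability is the notion of Tian and Donaldson, as extended to K\"ahler classes in \cite{DR,SD}.

\begin{conjecture*}[Yau--Tian--Donaldson, for K\"ahler classes]
Let $X$ be a compact K\"ahler manifold without non-zero holomorphic vector fields. A K\"ahler class on $X$ contains a cscK metric if and only if it is $K$-stable.
\end{conjecture*}

It is true for the anticanonical class of a Fano manifold \cite{CDS,Tian15}. In that case it suffices to use test configurations with irreducible central fibre \cite{LX}, or to test one divisor over $X$ at a time \cite{Fujita,Li}. For arbitrary classes, Trusiani \cite{Tr1,Tr2} proved that existence is equivalent to \emph{uniform} $K$-stability. Following \cite{ACGT}, J.~Liu proposed a fivefold with a $\mathbb{G}_m$-action as a counterexample to the conjecture for line bundles. Tian and Zhang \cite{TZ} showed that this fivefold is no longer polystable once test configurations may carry real classes, as they do in the K\"ahler setting.

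For del Pezzo surfaces, the known results point towards the conjecture. Donaldson proved its polystable version for polarized toric surfaces \cite{Don09}. Zhang and Zhou \cite{ZZ} proved it for polarized surfaces with $K_S\cdot L<0$ and $3K_S^2L^2>2(K_S\cdot L)^2$, using only test configurations with normal central fibre (see also \cite{LW}). The problem of deciding which polarizations of a del Pezzo surface are stable was posed by Cheltsov and Martinez-Garcia \cite{CM}. They found unstable regions by flopping the slope test configurations of Ross and Thomas \cite{RT,CR}.

We show that the conjecture is false for every del Pezzo surface of degree at most $2$. Throughout the paper, \emph{$S$ is the blow-up of $\PP^2$ at $n\geqslant 7$ distinct points $p_1,\ldots,p_n$, no three on a line and no six on a conic.} Every smooth del Pezzo surface of degree $1$ or $2$ is of this form. These del Pezzo surfaces are K\"ahler--Einstein \cite{Tian90} and have finite automorphism groups.

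\begin{theorem}
\label{theorem:YTD}
The surface $S$ has a $K$-stable K\"ahler class that contains no cscK metric.
\end{theorem}

Our second result is about line bundles. Dervan and Legendre \cite{DL} extended the invariant $\beta$ of Fujita and Li to arbitrary polarizations. We recall it, and the associated norm $j$, in Example~\ref{example:divisor}.

\begin{theorem}
\label{theorem:valuative}
There is a non-empty open subset of the ample cone of $S$ such that every $\QQ$-divisor $L$ in it is $K$-unstable, although for some $\delta>0$ one has
$$
\beta_L(F)\geqslant\delta\, j_L(F)
$$
for all prime divisors $F$ over $S$. In particular, every destabilizing test configuration of $(S,L)$ has reducible central fibre.
\end{theorem}

Thus the theorems of Li--Xu and Fujita--Li do not extend to other polarizations of a Fano manifold. For general varieties such a failure was expected \cite{BJ}, and \cite{ZZ} contains $K$-unstable surfaces that are stable for test configurations with normal central fibre.

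To state the result behind both theorems, let $H$ be the class of a line, let $E_i$ be the exceptional curves, and write
$$
L=H-\sum_{i=1}^n m_iE_i,\qquad \nu=\frac{-K_S\cdot L}{L^2}.
$$
For small positive $m_1,m_2,\alpha_1,\alpha_2$, consider the polygons
\begin{align*}
\Pi&=\big\{y\in\RR^2_{\geqslant 0}\ \big|\ y_1+y_2\leqslant 1,\ y_1\leqslant 1-m_1,\ y_2\leqslant 1-m_2\big\},\\
T&=\big\{y\in\RR^2_{\geqslant 0}\ \big|\ y_1/\alpha_1+y_2/\alpha_2\leqslant 1\big\},
\end{align*}
and let $\Delta$ be the closure of $\Pi\setminus T$. It is a hexagon, and we call its side $\Delta\cap T$ the \emph{cut}. Let $\sigma$ be the measure on $\partial\Delta$ that is zero on the cut and is the lattice length on the other five sides. We say that $\Delta$ is \emph{balanced} if $\sigma$ and $\Delta$ have the same barycentre.

\begin{theorem}
\label{theorem:main}
After renumbering the points, there are an open set $U$ of K\"ahler classes $L=H-\sum m_iE_i$, and analytic functions $\alpha_1>\alpha_2>0$ of $(m_1,m_2)$ on it, for which $\Delta$ is balanced and the following holds. Put $\kappa=\sigma(\partial\Delta)/(2\,\mathrm{area}(\Delta))$.
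\begin{enumerate}
\item For every $L\in U$, the infimum of $\DF/J$ over all test configurations of positive norm $J$ equals $2(\kappa-\nu)$. It is attained if and only if $\alpha_2/\alpha_1\in\QQ$.
\item A class $L\in U$ contains a cscK metric if and only if $\kappa>\nu$. It is $K$-stable if and only if either $\kappa>\nu$, or $\kappa=\nu$ and $\alpha_2/\alpha_1\notin\QQ$.
\item The wall $W=\{\kappa=\nu\}\subset U$ is a non-empty smooth hypersurface across which $\kappa-\nu$ changes sign, and $\alpha_2/\alpha_1$ has no critical points on $W$.
\end{enumerate}
\end{theorem}

So almost every class in $W$ is a counterexample, and Theorem~\ref{theorem:YTD} follows.

Let us explain the mechanism. The $m_i$ are small, and $m_1\approx m_2\approx m_3+\cdots+m_n$. Hence the weighted points are close to being strictly semistable in the sense of geometric invariant theory, which is the case not decided by \cite{APS,Stoppa}. The best degeneration of $S$ has two components. One is the toric surface of $\Delta$. The other is a weighted projective plane blown up at $p_3,\ldots,p_n$. Five of these points lie on a conic, which makes the second component nearly log Calabi--Yau, and we show that it is stable. The slope of the cut is forced by the balancing condition, and it varies along the wall. When it is irrational, no test configuration realizes the cut, whatever real class it carries.

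Our results have two limitations. They describe only an open piece of the K\"ahler cone. Also, the classes in Theorem~\ref{theorem:YTD} are irrational: in Appendix~\ref{section:rational} we show that the conjecture holds for the rational classes in $U$. We do not know whether it holds for all line bundles on del Pezzo surfaces.

The paper is organized as follows. Section~\ref{section:stability} fixes definitions, and Section~\ref{section:Zariski} expresses the invariants through Zariski decompositions. Sections~\ref{section:hexagons} and~\ref{section:top} treat the two components. In Section~\ref{section:DF} we combine them and prove Theorems~\ref{theorem:valuative} and~\ref{theorem:main}.

\section{What is a $K$-stable K\"ahler class?}
\label{section:stability}

Since $S$ is rational, its K\"ahler classes are the classes of ample $\RR$-divisors. Let $L$ be one of them.

\begin{definition}
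A \emph{test configuration} of $(S,L)$ consists of a normal projective threefold $\XX$ with a $\mathbb{G}_m$-action, an equivariant morphism $p\colon\XX\to\PP^1$ that is equivariantly the trivial family with fibre $S$ over $\PP^1\setminus\{0\}$, and a $p$-nef class $\LL\in N^1(\XX)_{\RR}$ that restricts to $L$ on a general fibre.
\end{definition}

Let $\XX_0$ be the fibre over $0$. The Donaldson--Futaki invariant, the Mabuchi invariant and the norm are
\begin{gather*}
\DF=\frac{2}{3}\nu\LL^3+\LL^2\cdot\big(K_{\XX}-p^*K_{\PP^1}\big),\\
M=\DF-\LL^2\cdot\big(\XX_0-\XX_{0,\mathrm{red}}\big),\qquad J=\LL\cdot L^2-\frac{1}{3}\LL^3,
\end{gather*}
where $J$ is computed on a model dominating $S\times\PP^1$. They are continuous in $\LL$ and do not change under birational pullback. One has $\DF\geqslant M$ and $J\geqslant 0$, and $J=0$ characterizes trivial test configurations \cite{BHJ,Tr2}.

\begin{definition}
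The class $L$ is \emph{$K$-unstable} if $\DF<0$ for some test configuration. It is \emph{$K$-stable} if it is not $K$-unstable and $\DF>0$ whenever $J>0$. It is \emph{uniformly $K$-stable} if there is $\delta>0$ with $\DF\geqslant\delta J$ for all test configurations.
\end{definition}

The K\"ahler test configurations of \cite{DR,SD} can be pulled back to blow-ups of $S\times\PP^1$. So a class that is $K$-stable in our sense is $K$-stable in theirs.

The surface $S$ has no non-zero holomorphic vector fields. We use three facts about its cscK metrics.
\begin{itemize}
\item The classes that contain one form an open set \cite{LS}.
\item If a rational class contains one, then $\DF\geqslant 0$ for every test configuration with $\LL$ rational and $p$-ample \cite{Don05}.
\item Every uniformly $K$-stable class contains one \cite[Theorem~A]{Tr2}.
\end{itemize}
The last fact is not needed for Theorems~\ref{theorem:YTD} and~\ref{theorem:valuative}.

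If $\LL$ is rational and $p$-ample, the test configuration has a \emph{Duistermaat--Heckman measure} \cite{BHJ}. We normalize it to have mass $L^2$, and translate it so that the maximum of its support is $0$. We say that a measure on $\RR$ has \emph{rational slopes} if, outside a finite set, it has a locally affine density with rational derivative.

\begin{lemma}
\label{lemma:approximation}
After a birational pullback, the class $\LL$ of any test configuration is a limit of rational $p$-ample classes whose Duistermaat--Heckman measures converge to a measure with rational slopes.
\end{lemma}

\begin{proof}
We may assume that $\XX$ is smooth and that $\XX_0=\sum b_jX_j$ has smooth components. For a rational $p$-ample class, the measure is the sum of the measures of the $\mathbb{G}_m$-surfaces $X_j$, taken with multiplicities $b_j$ \cite{BHJ}. By the Duistermaat--Heckman theorem \cite{DH}, its density is affine between the weights of the finitely many fixed components. The derivative is a combination of degrees of orbifold circle bundles, so it lies in a finite set of rational numbers that depends only on $\XX$. Now take rational $p$-ample classes converging to $\LL$, and pass to a subsequence along which the weights and the measures converge.
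\end{proof}

\section{Filtrations and Zariski decompositions}
\label{section:Zariski}

Let $A$ be an ample $\QQ$-divisor on a normal projective surface $X$. We often omit pullbacks from the notation, and the integer $k$ is always sufficiently divisible.

\begin{definition}
A \emph{divisorial filtration} of $(X,A)$ consists of a birational morphism $\pi\colon\widetilde{X}\to X$ from a smooth projective surface, a real number $\tau>0$, and effective $\RR$-divisors
$$
Z_t=\sum_F z_F(t)F,\qquad 0\leqslant t\leqslant\tau,
$$
on $\widetilde{X}$. We require that the sum is finite, that each $z_F$ is convex and piecewise affine with $z_F(0)=0$, and that $A-Z_t$ is big for $t<\tau$.
\end{definition}

Let $A-Z_t=P_t+N_t$ be the Zariski decomposition, and let $D_t$ be the reduced support of $Z_t$. We call the components of $D_t$ \emph{active}. We will often use the following fact:
\begin{equation}
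\label{equation:null}
\begin{gathered}
P_t\cdot F=0\ \text{ if $F$ is not active, and $F$ is either}\\
\text{$\pi$-exceptional or a component of $A-P_t$.}
\end{gathered}
\end{equation}
In the second case, $F$ is a component of $N_t$. In the first case, adding multiples of $F$ to $A-Z_t$ creates no new sections, while the derivative of the volume in this direction is $2P_t\cdot F$.

Put $V_k^t=H^0(\widetilde{X},\lfloor k(A-Z_t)\rfloor)\subset H^0(X,kA)$.

\begin{lemma}
\label{lemma:count}
As $k\to\infty$, one has
$$
\int_0^\tau\dim V_k^t\,dt=\frac{k^2}{2}\int_0^\tau P_t^2\,dt-\frac{k}{2}\int_0^\tau\big(K_{\widetilde{X}}+D_t\big)\cdot P_t\,dt+o(k).
$$
Let $E\subset\widetilde{X}$ be a prime divisor, and let $V_k^t(-E)\subset V_k^t$ consist of the sections of $kA$ that vanish along $E$. If $\dim V_k^t$ is replaced by the mean of $\dim V_k^t$ and $\dim V_k^t(-E)$, then the same formula holds with $D_t\cup E$ in place of $D_t$.
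\end{lemma}

\begin{proof}
The coefficients of $Z_t+N_t$ are convex in $t$ and vanish at $0$, so they do not decrease. The components of $N_t$ are linearly independent. Hence only finitely many curves occur in all the $N_t$.

Each space in question is $H^0(k(A-Z_t)-\Gamma)$. Here $\Gamma$ is the fractional part of $k(A-Z_t)$, with $E$ added when we impose vanishing along an inactive $E$. Removing fixed components, we can write this space as $H^0(D)$ for an integral divisor $D=kP_t-\Gamma'$. The divisor $\Gamma'$ has coefficients in $[0,1]$ and agrees with $\Gamma$ outside $N_t$. By Riemann--Roch,
$$
\chi(D)=\frac{k^2}{2}P_t^2-\frac{k}{2}\big(K_{\widetilde{X}}+2\Gamma\big)\cdot P_t+O(1),
$$
and $h^2(D)$ is uniformly bounded by Serre duality.

Fix a smooth curve $C$ such that $C-K_{\widetilde{X}}-\Gamma'$ is ample for all possible $\Gamma'$. Then $H^1(D+C)=0$, so $h^1(D)=O(k)$ uniformly in $t$. For fixed $t<\tau$, the divisor $P_t$ is nef and big. So there is an effective integral divisor $\Theta$ such that $D-\Theta-K_{\widetilde{X}}$ is ample for all large $k$. Then $h^1(D)\leqslant h^1(D|_\Theta)$. This is bounded, because the degrees of $D$ on the components of $\Theta$ are bounded below. By dominated convergence, $\int_0^\tau h^1(D)\,dt=o(k)$.

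Finally, $z_F$ is strictly increasing and piecewise affine where it is positive. There the fractional part of $-kz_F(t)$ converges weakly to $\frac12$. Both formulas follow.
\end{proof}

For a divisorial filtration of $(S,L)$, with $L$ rational, put $\ell_t=-(K_{\widetilde{S}}+D_t)\cdot P_t$ and
\begin{equation}
\label{equation:MJ}
M=2\int_0^\tau\big(\nu P_t^2-\ell_t\big)dt,\qquad J=\int_0^\tau\big(L^2-P_t^2\big)dt.
\end{equation}
Its Duistermaat--Heckman measure is the measure on $[-\tau,0]$ that gives mass $P_t^2$ to $[t-\tau,0]$ for $t<\tau$. Rescaling $t$ dilates this measure, and multiplies $M$ and $J$ by the same factor. The formulas \eqref{equation:MJ} are a two-dimensional form of those in \cite{DL,BJ}.

\begin{example}
\label{example:TC}
A test configuration with $\LL$ rational and $p$-ample gives a divisorial filtration with the same $M$, $J$ and measure. Indeed, by \cite[\S\S5,7]{BHJ}, its filtration of $H^0(S,kL)$ is cut out by the valuations attached to the components of $\XX_0$. After a shift, it is a divisorial filtration with the same measure and the same $J$. To compare $M$, make a base change and normalize so that $\XX_0$ is reduced. This multiplies both versions of $M$ by the same factor. Now $M=\DF$, and the total weight of $H^0(\XX_0,k\LL)$ is $k\int_0^\tau\dim V_k^t\,dt$. If the total weight is $b_0k^3+b_1k^2+O(k)$, then
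\begin{equation}
\label{equation:weights}
\DF=4(\nu b_0-b_1).
\end{equation}
So Lemma~\ref{lemma:count} gives \eqref{equation:MJ}.
\end{example}

\begin{example}
\label{example:divisor}
Let $Z_t=tF$ for a prime divisor $F$ over $S$, and let $\tau$ be the pseudo-effective threshold. By \eqref{equation:null},
$$
M=A_S(F)L^2+2\nu\int_0^\tau P_t^2\,dt+2\int_0^\tau K_S\cdot P_t\,dt,
$$
where $A_S(F)$ is the log discrepancy. This is the invariant $\beta_L(F)$ of \cite{DL}, and we write $j_L(F)$ for $J$. Up to rescaling, every non-trivial test configuration as in Example~\ref{example:TC} with irreducible central fibre gives a filtration of this form.

If instead $F\subset S$ is a smooth curve and $\tau$ is smaller, then \eqref{equation:MJ} recovers the formulas for the slope and flop slope test configurations in \cite[\S3]{CM}.
\end{example}

\section{Ample classes and balanced hexagons}
\label{section:hexagons}

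\begin{lemma}
\label{lemma:transversal}
After renumbering $p_1,\ldots,p_7$, the line through $p_1$ and $p_2$ is transversal to the conic $Q$ through $p_3,\ldots,p_7$.
\end{lemma}

\begin{proof}
The blow-up of the first seven points is a double plane branched over a smooth quartic. The $21$ pairs consisting of a line and its complementary conic lie over distinct bitangents. Such a pair is tangent only if the bitangent is the tangent at a hyperflex. A smooth quartic has at most $12$ hyperflexes.
\end{proof}

We fix such a numbering. For a real number $\kappa$, consider Donaldson's functional \cite{Don02}, with the sign suited to concave functions:
$$
\Lambda(g)=2\kappa\int_\Delta g\,dy-\int_{\partial\Delta}g\,d\sigma.
$$
It vanishes on affine functions exactly when $\Delta$ is balanced and $\kappa$ is as in Theorem~\ref{theorem:main}. Put $o=(\frac13,\frac13)$.

\begin{lemma}
\label{lemma:balanced}
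There are analytic functions $m_1,m_2,\kappa$ of $(\alpha_1,\alpha_2)$ near the origin for which $\Lambda$ vanishes on affine functions. To first order, $m_1=m_2=\alpha_1+\alpha_2$ and $\kappa=3-3(\alpha_1+\alpha_2)$. For small $\varepsilon>0$, the map $(\alpha_1,\alpha_2)\mapsto(m_1,m_2)$ is invertible near $(\varepsilon,\varepsilon)$.
\end{lemma}

\begin{proof}
For affine $g$, the number $\Lambda(g)$ is a polynomial in $m_1,m_2,\alpha_1,\alpha_2$ and $\kappa-3$. It has no constant term, and its linear part is
$$
(\kappa-3)g(o)+m_1g(1,0)+m_2g(0,1)+(\alpha_1+\alpha_2)g(0,0).
$$
The implicit function theorem gives the first two assertions.

By symmetry, $(1,1)$ and $(1,-1)$ are eigenvectors of the Jacobian of our map at $(\varepsilon,\varepsilon)$, and $\kappa$ is stationary along $(1,-1)$. The first eigenvalue is $2+O(\varepsilon)$. The terms of $\Lambda(y_1-y_2)$ that involve $\alpha_1$ or $\alpha_2$ are
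$$
\frac{\alpha_1^2-\alpha_2^2}{2}-\frac{\kappa\alpha_1\alpha_2(\alpha_1-\alpha_2)}{3}.
$$
Their derivative along $(1,-1)$ is $2\varepsilon-\frac23\kappa\varepsilon^2\neq0$. So $(m_1,m_2)$ cannot be stationary in this direction, and the second eigenvalue is not zero.
\end{proof}

From now on, $\kappa$ is the resulting function of $(m_1,m_2)$. For any $\alpha_1,\alpha_2$, balanced or not, put
$$
\ell=\alpha_1+\alpha_2-\sum_{i\geqslant3}m_i,\qquad v=\alpha_1\alpha_2-\sum_{i\geqslant3}m_i^2.
$$
Then
\begin{equation}
\label{equation:split}
-K_S\cdot L=\sigma(\partial\Delta)+\ell,\qquad L^2=2\,\mathrm{area}(\Delta)+v.
\end{equation}
In particular, $(\nu-\kappa)L^2=\ell-\kappa v$ when $\Delta$ is balanced.

Fix a small $\varepsilon>0$. The \emph{base tuple} has $\alpha_1=\alpha_2=\varepsilon$, the values of $m_1=m_2$ given by Lemma~\ref{lemma:balanced}, and
$$
m_3=\cdots=m_7=\mu,\qquad m_8=\cdots=m_n=0.
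$$
Here $\mu=\frac25\varepsilon+O(\varepsilon^2)$ is chosen so that $\ell=\kappa v$. Then $v=\frac15\varepsilon^2+O(\varepsilon^3)$ is positive, and so $2\varepsilon-5\mu=\kappa v>0$.

We call a tuple $(m_1,\ldots,m_n,\alpha_1,\alpha_2)$ \emph{admissible} if it lies in a small open neighbourhood of the base tuple, $\alpha_1>\alpha_2$, and all $m_i>0$. Then $L$ is ample. The order of the choices matters: \emph{we first take $\varepsilon$ small, and then take the neighbourhood small in terms of $\varepsilon$.} Thus $|\ell-\kappa v|$, $\alpha_1-\alpha_2$ and $m_8,\ldots,m_n$ may be assumed smaller than any given positive constant that depends only on $\varepsilon$ and $n$.

Let $U$ be the set of classes $L$ whose tuple, with the balanced values of $\alpha_1$ and $\alpha_2$, is admissible.

\begin{proof}[Proof of Theorem~\ref{theorem:main}(3)]
By Lemma~\ref{lemma:balanced}, we can use $\alpha_1,\alpha_2,m_3,\ldots,m_n$ as coordinates. The derivative of $\ell-\kappa v$ with respect to $m_3$ is $2\kappa m_3-1\neq0$. So near the base tuple the equation $\kappa=\nu$ expresses $m_3$ as an analytic function of the other coordinates.
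\end{proof}

The next estimate is the usual integration along rays from an interior point (cf.\ \cite{Don02}).

\begin{lemma}
\label{lemma:hexagon}
Fix an admissible tuple. Let $G$ be a bounded concave function on $\Delta$, and let $g\geqslant G$ be an affine function with $g(o)=G(o)$. Then
$$
\Lambda(G)\geqslant\Lambda(g)+\int_\Delta(g-G)\,dy.
$$
\end{lemma}

\begin{proof}
The function $f=g-G$ is convex and non-negative, and $f(o)=0$. Cut $\Delta$ into six triangles with apex $o$. Each of the three long sides is at lattice distance $\frac13$ from $o$. By convexity, the integral of $f$ over the corresponding triangle is at most $\frac19$ of its integral over that side.

Slice each of the other three triangles parallel to its short side. A slice has length $O(\varepsilon)$, and it lies on a chord of $\Delta$ with both ends on long sides. On the slice, $f$ is at most the sum of its values at these ends. Altogether,
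$$
\int_\Delta f\,dy\leqslant\Big(\frac19+O(\varepsilon)\Big)\int_{\partial\Delta}f\,d\sigma.
$$
Since $2\kappa+1=7+O(\varepsilon)$, we get $\Lambda(-f)\geqslant\int_\Delta f\,dy$.
\end{proof}

\section{Blow-ups of weighted projective planes}
\label{section:top}

Choose coordinates $x_1,x_2$ on the complement $\mathbb{A}^2$ of the line through $p_1$ and $p_2$, so that $p_1$ and $p_2$ are the points at infinity of the two axes. Fix an admissible tuple with $\alpha_2/\alpha_1=a/b$, where $a<b$ are coprime positive integers.

Compactify $\mathbb{A}^2$ to $\PP(1,a,b)$ by giving $x_1,x_2$ the weights $a,b$, and let $E$ be the curve at infinity. Let $Y$ be the blow-up of $\PP(1,a,b)$ at $p_3,\ldots,p_n$. We keep the names $E_i$ for the exceptional curves and $Q$ for the proper transform of the conic. Put
$$
h=bE,\qquad P=\alpha_2h-\sum_{i\geqslant3}m_iE_i,\qquad B=-(K_Y+E).
$$
Then $B\equiv(1+a/b)h-\sum_{i\geqslant3}E_i$. Since the conic misses $p_2$, we have $Q\equiv2h-E_3-\cdots-E_7$. Moreover,
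$$
h^2=\frac{\alpha_1}{\alpha_2},\qquad P\cdot h=\alpha_1,\qquad P^2=v,\qquad B\cdot P=\ell.
$$
The integers $a$ and $b$ are unbounded, so we need estimates that do not depend on them. By an \emph{affine curve} we mean the proper transform on $Y$ of an irreducible curve in $\mathbb{A}^2$.

\begin{lemma}
\label{lemma:ample}
Suppose that the coefficients of $P'=\alpha'h-\sum_{i\geqslant3}m_i'E_i$ differ by at most $\varepsilon/(50n)$ from the values of $\alpha_2$ and $m_i$ in the base tuple. Then $P'\cdot C\geqslant\frac{\varepsilon}{10}h\cdot C$ for every affine curve $C\neq Q$. The class $P$ is ample.
\end{lemma}

\begin{proof}
Let $d$ be the usual degree of $C$. Then $h\cdot C\geqslant d$ and $E_i\cdot C\leqslant d$. By B\'ezout's theorem, $(E_3+\cdots+E_7)\cdot C\leqslant2d$. The first assertion follows from $\varepsilon-2\mu>\varepsilon/5$. Next, $P\cdot Q=2\alpha_1-m_3-\cdots-m_7$ is positive because $2\varepsilon>5\mu$. The numbers $P\cdot E$, $P\cdot E_i$ and $P^2$ are positive too, so $P$ is ample.
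\end{proof}

For a prime divisor $F$ over $Y$, let $A(F)$ be its log discrepancy with respect to the pair $(Y,E)$.

\begin{lemma}
\label{lemma:lct}
Let $\Gamma$ be an effective $\RR$-divisor on $\PP(1,a,b)$ that does not contain $E$. Then $\ord_F(\Gamma)\leqslant2(h\cdot\Gamma)A(F)$ for every $F$.
\end{lemma}

\begin{proof}
We may assume that $h\cdot\Gamma=1$. Then $\Gamma|_E$ has degree $1/b$, and the different of $E$ has coefficients at most $1-1/b$. By inversion of adjunction \cite{Kawakita}, the pair $(\PP(1,a,b),E+\Gamma)$ is log canonical near $E$. Over $\mathbb{A}^2$, the usual degree of $\Gamma$ is at most $1$. So its total transform on $Y$ has multiplicity at most $2$ at every point, and half of it is log canonical.
\end{proof}

The following proposition is a uniform $K$-stability statement for the pair $(Y,E)$.

\begin{proposition}
\label{proposition:top}
Suppose that the tuple is rational. For a divisorial filtration of $(Y,P)$, put $\ell_t=-(K_{\widetilde{Y}}+(D_t\cup E))\cdot P_t$. Then
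$$
\int_0^\tau(\ell-\ell_t)\,dt\geqslant\frac{21}{20}\,\kappa\int_0^\tau\big(P^2-P_t^2\big)dt.
$$
\end{proposition}

\begin{proof}
Fix $t<\tau$. Put $R=\pi^*P-P_t$, and write $R_Y=\pi_*R=zh+R_0$, where $R_0$ does not contain $E$. Put
$$
w=\sqrt{P_t^2/P^2},\qquad e=\sum_{F\ \mathrm{active}}A(F)\,P_t\cdot F,\qquad\rho=\kappa P^2,\qquad w_0=10^{-3}.
$$
By \eqref{equation:null}, we have
\begin{equation}
\label{equation:perimeter}
\ell-\ell_t=B\cdot R_Y+e.
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}
\label{equation:entropy}
z+e\geqslant10^4\rho\,w(1-w).
\end{equation}
Since $P_t$ is nef and big, it is numerically equivalent to an effective $\RR$-divisor $\Xi$ whose coefficient along $E$ is arbitrarily small. Write the image of $R+\Xi$ in $\PP(1,a,b)$ as $z'h+\Gamma$, where $\Gamma$ does not contain $E$. Then $z'$ is arbitrarily close to $z$, and $h\cdot\Gamma\leqslant\alpha_1$. As $R+\Xi\equiv\pi^*P$, the divisor $R+\Xi$ is the pullback of $z'h+\Gamma-\sum_{i\geqslant3}m_iE_i$. So Lemma~\ref{lemma:lct} gives
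$$
\ord_F(R)\leqslant z\,\ord_F(h)+2\alpha_1A(F)
$$
for every $F$. Multiply by $P_t\cdot F$, sum over the active curves, and use \eqref{equation:null}. We obtain
$$
R\cdot P_t\leqslant z\,h\cdot P_t+2\alpha_1e\leqslant2\alpha_1(z+e).
$$
By the Hodge index theorem, $R\cdot P_t=P\cdot P_t-P_t^2\geqslant P^2w(1-w)$. This proves \eqref{equation:entropy}, since $2\alpha_1\kappa\leqslant10^{-4}$ for small $\varepsilon$.

\emph{Step 2.} We claim that $\ell-\ell_t\geqslant-\rho$, and that
\begin{equation}
\label{equation:pointwise}
\ell-\ell_t\geqslant\rho(1-w^2)+\frac{\rho}{2}w^2(1-w)\quad\text{if } w\geqslant w_0.
\end{equation}
By \eqref{equation:entropy}, the inequality \eqref{equation:pointwise} holds whenever $\ell-\ell_t\geqslant\frac12(z+e)$. There are three cases.

\emph{Case 1: $R_Y$ contains $Q$.} Let $q$ be the equation of the conic. By Lemma~\ref{lemma:transversal}, the form $dx_1\wedge dx_2/q$ has simple poles along a normal crossing divisor in $\PP^2$. So it has at most simple poles on every model. On $Y$, its poles lie in $E\cup Q$. Represent $K_{\widetilde{Y}}$ by this form. Then every curve with negative coefficient in $K_{\widetilde{Y}}+(D_t\cup E)$ is inactive, and is either $\pi$-exceptional or equal to $Q$. By \eqref{equation:null}, we get $\ell_t\leqslant0$. Hence $\ell-\ell_t\geqslant\ell\geqslant\rho(1-w_0^2/2)$, because $|\ell-\kappa v|$ is small. Both claims follow.

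\emph{Case 2: $R_Y$ contains no affine curve.} Since $B\cdot h\geqslant2$ and $B\cdot E_i=1$, formula \eqref{equation:perimeter} gives $\ell-\ell_t\geqslant z+e$.

\emph{Case 3: $R_Y$ does not contain $Q$, but contains an affine curve $C$.} We have
$$
B\equiv Q-\Big(1-\frac{\alpha_2}{\alpha_1}\Big)h-\sum_{i\geqslant8}E_i.
$$
Here $Q\cdot R_Y\geqslant2z$. Since $P-R_Y=\pi_*P_t$ is nef, we also have $h\cdot R_Y\leqslant\alpha_1$ and $E_i\cdot R_Y\leqslant m_i$. Hence
$$
\ell-\ell_t\geqslant z+e-\delta,\qquad\text{where }\ \delta=\alpha_1-\alpha_2+\sum_{i\geqslant8}m_i.
$$
We may assume that $\delta\leqslant\rho$. It remains to bound $z+e$ from below, for $w\geqslant w_0$, by a positive constant depending only on $\varepsilon$ and $n$. Then we may also assume that $2\delta\leqslant z+e$.

We have $0\leqslant P\cdot R_Y\leqslant(1-w)P^2$. Since $(\pi_*P_t)^2\geqslant P_t^2$, we also have $R_Y^2\geqslant-(1-w^2)P^2$. The intersection form is $\mathrm{diag}(\alpha_1/\alpha_2,-1,\ldots,-1)$ in the basis $h,E_3,\ldots,E_n$. So, by the Hodge index theorem, the coordinates of $R_Y$ in this basis tend to $0$ as $w\to1$, uniformly in the tuple. Thus there is $c>0$, depending only on $\varepsilon$ and $n$, such that Lemma~\ref{lemma:ample} applies to $\pi_*P_t$ when $w\geqslant1-c$. For such $w$, \eqref{equation:null} and Lemma~\ref{lemma:lct} give
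$$
\frac{\varepsilon}{10}\,h\cdot C\leqslant P_t\cdot\pi^*C=\sum_{F\ \mathrm{active}}\ord_F(C)\,P_t\cdot F\leqslant2(h\cdot C)e,
$$
so $e\geqslant\varepsilon/20$. For $w_0\leqslant w\leqslant1-c$, we get $z+e\geqslant10\rho c$ from \eqref{equation:entropy}. This completes Step~2.

\emph{Step 3.} Put $\psi(w)=\frac12w^2(1-w)-\frac1{20}(1-w^2)$ for $w\geqslant w_0$, and $\psi(w)=-3$ for $w<w_0$. By Step~2, it suffices to show that $\int_0^\tau\psi(w(t))\,dt\geqslant0$.

The function $\psi$ changes sign once on $(0,1)$, from negative to positive. Moreover, $\psi(1)=0$ and $\int_0^1\psi\,dw\geqslant\frac1{120}-3w_0>0$. The function $w(t)$ is non-increasing and concave, because the square root of the volume is concave on the big cone and the $z_F$ are convex. Also $w(0)=1$. So the image of $dt$ under $w$ is the sum of a mass at $1$ and a measure with non-decreasing density on $(0,1)$. The integral of $\psi$ against such a measure is non-negative.
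\end{proof}

\section{Computing Donaldson--Futaki invariants}
\label{section:DF}

We first construct the test configurations that approach the infimum.

\begin{lemma}
\label{lemma:construction}
Fix an admissible tuple with $\alpha_2/\alpha_1\in\QQ$, and let $g=1-y_1/\alpha_1-y_2/\alpha_2$. Then $(S,L)$ has a $p$-ample test configuration with $J>0$ and
$$
\frac{\DF}{J}=\frac{\int_{\partial\Delta}g\,d\sigma}{\int_\Delta g\,dy}-2\nu.
$$
Its class is rational if the tuple is rational.
\end{lemma}

\begin{proof}
Put $f=a\alpha_1g=a\alpha_1-ay_1-by_2$. The polygon $\Pi$ defines the blow-up of $\PP^2$ at $p_1$ and $p_2$. For $N\gg0$, the polytope
$$
\big\{(y,t)\in\Pi\times\RR\ \big|\ -N\leqslant t\leqslant\min(f(y),0)\big\}
$$
defines a toric test configuration of this surface \cite{Don02}. Its central fibre is the reduced union of the toric surface of $\Delta$ and $\PP(1,a,b)$, and its total space contains $\mathbb{A}^2\times\PP^1$. Blow up the curves $\{p_i\}\times\PP^1$ for $i\geqslant3$, and subtract the exceptional divisors with coefficients $m_i$. The second component becomes $(Y,P)$. So we get a test configuration of $(S,L)$, which is $p$-ample by Lemma~\ref{lemma:ample}.

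Suppose that the tuple is rational. The non-zero weights on $H^0(\XX_0,k\LL)$ are the numbers $kf(y/k)$, where $y$ runs over the lattice points of $k\Delta$ off the cut. Their sum is $k^3\int_\Delta f\,dy+\frac12k^2\int_{\partial\Delta}f\,d\sigma+O(k)$. So $J=-2\int_\Delta f\,dy$, and \eqref{equation:weights} gives $\DF=4\nu\int_\Delta f\,dy-2\int_{\partial\Delta}f\,d\sigma$. These formulas extend by continuity to real tuples with the same $a$ and $b$.
\end{proof}

For the lower bound, we cut an arbitrary filtration into two parts, using the concave transform of \cite{BC,WN}.

\begin{proposition}
\label{proposition:cut}
There is $c>0$ with the following property. Fix a rational admissible tuple and a divisorial filtration of $(S,L)$. Then there are a convex body $\Omega$, with $\Delta\subset\Omega\subset\Pi$ and $\mathrm{area}(\Omega\cap T)=v/2$, and a bounded concave function $G\leqslant0$ on $\Omega$, such that $G_*(2\,dy)$ is the Duistermaat--Heckman measure and
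$$
\frac{M}{2}-(\kappa-\nu)J\geqslant\Lambda(G)+c\int_{\Omega\cap T}|G|\,dy.
$$
\end{proposition}

\begin{proof}
The space $H^0(S,kL)$ consists of the polynomials in $x_1,x_2$ that have Newton polygon in $k\Pi$ and multiplicity at least $km_i$ at $p_i$ for $i\geqslant3$. Its subspace of polynomials with Newton polygon in $kT$ is $H^0(Y,kP)$.

The invariants \eqref{equation:MJ} do not change if we pass to a higher model and take the proper transform of $Z_t$. So we may assume that $\widetilde{S}$ dominates $Y$. Represent $H$ by the total transform of the line at infinity. Then $L-P$ is an effective divisor on $\widetilde{S}$, because $H^0(kP)\subset H^0(kL)$ and $P$ is semiample.

Let $Z_t'$ be the coefficientwise maximum of $Z_t-(L-P)$ and $0$. Let $\tau'$ be the supremum of the $t<\tau$ for which $P-Z_t'$ is big. This defines a divisorial filtration of $(Y,P)$, whose spaces are $V_k^t\cap H^0(Y,kP)$. These intersections vanish for $t>\tau'$, by convexity of $Z_t'$. We denote by $P_t'$ and $\ell_t'$ the data that Proposition~\ref{proposition:top} attaches to this filtration.

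Order the monomials $x_1^{y_1}x_2^{y_2}$ by $ay_1+by_2$, and then by $y_1$. Let $\Omega\subset\Pi$ be the Okounkov body of $L$ defined by leading exponents. By \cite{BC}, there is a concave function $\Phi\colon\Omega\to[0,\tau]$ with supremum $\tau$ and the following property. For $t<\tau$, the leading exponents of $V_k^t$, divided by $k$, lie in $\{\Phi\geqslant t\}$, and $k^{-2}$ times their counting measure converges to the Lebesgue measure of this set.

A section lies in $H^0(Y,kP)$ exactly when its leading exponent lies in $kT$. So, putting $\Sigma=\Omega\cap T$, we have
$$
2\,\mathrm{area}\{\Phi\geqslant t\}=P_t^2,\qquad 2\,\mathrm{area}\big(\Sigma\cap\{\Phi\geqslant t\}\big)=(P_t')^2
$$
for $t<\tau$ and $t<\tau'$, respectively. Also $\Phi\leqslant\tau'$ in the interior of $\Sigma$. Taking $t=0$ and using \eqref{equation:split}, we see that $\mathrm{area}(\Sigma)=v/2$ and $\Delta\subset\Omega$. Put $G=\Phi-\tau$.

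Now count the leading exponents, sharing those on the cut equally between the two sides. This gives
\begin{multline}
\label{equation:count}
\int_0^\tau\dim V_k^t\,dt\leqslant{\sum_{y\in k\Delta\cap\mathbb{Z}^2}}^{\!\!\!\prime}\ \Phi(y/k)\\
+\frac12\int_0^{\tau'}\Big(\dim\big(V_k^t\cap H^0(kP)\big)+\dim\big(V_k^t\cap H^0(kP-E)\big)\Big)dt,
\end{multline}
where the prime means that points on the cut have weight $\frac12$.

To estimate the sum, take a unimodular triangulation of a multiple of $\Delta$, and subdivide its triangles in the standard way to triangulate $k\Delta$. With boundedly many exceptions, an interior lattice point lies on six triangles and a boundary one lies on three. The piecewise affine interpolation of $\Phi$ lies below $\Phi$. Hence the sum over the interior points, plus half the sum over the boundary points, is at most $k^2\int_\Delta\Phi\,dy+O(1)$. So the primed sum is at most
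$$
k^2\int_\Delta\Phi\,dy+\frac k2\int_{\partial\Delta}\Phi\,d\sigma+O(1).
$$
Apply Lemma~\ref{lemma:count} to both integrals in \eqref{equation:count}. The coefficient of $k^2$ is $\int_\Omega\Phi\,dy$ on both sides. Comparing the coefficients of $k$, we get
$$
\int_0^\tau\ell_t\,dt\leqslant\int_{\partial\Delta}\Phi\,d\sigma+\int_0^{\tau'}\ell_t'\,dt.
$$
Put $I=\int_\Sigma(\tau'-\Phi)\,dy$. By \eqref{equation:MJ}, \eqref{equation:split} and Proposition~\ref{proposition:top},
\begin{align*}
\frac M2-(\kappa-\nu)J&=\int_0^\tau\Big(-K_S\cdot L-\ell_t-\kappa\big(L^2-P_t^2\big)\Big)dt\\
&\geqslant\Lambda(G)+\int_0^{\tau'}\Big(\ell-\ell_t'-\kappa\big(v-(P_t')^2\big)\Big)dt+(\tau-\tau')(\ell-\kappa v)\\
&\geqslant\Lambda(G)+\frac{\kappa}{10}I-(\tau-\tau')\,|\ell-\kappa v|.
\end{align*}

It remains to bound $\tau-\tau'$. The area of $\Sigma$ is about a fifth of that of $T$. So $\Sigma\cap\frac{29}{30}T$ has area at least $v/4$. Put $s=\alpha_2/30$. If $y$ is an interior point of $\Sigma\cap\frac{29}{30}T$ and $y'\in\Omega$, then $(1-s)y+sy'$ is an interior point of $\Sigma$. Concavity gives $\tau'\geqslant(1-s)\Phi(y)+s\tau$, and hence $\tau'-\Phi(y)\geqslant s(\tau-\tau')$. Therefore $\tau-\tau'\leqslant CI$, where $C$ depends only on $\varepsilon$. Since $|\ell-\kappa v|$ is small and $\int_\Sigma|G|\,dy=I+(\tau-\tau')v/2$, the proposition follows.
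\end{proof}

For $L\in U$, with the balanced values of $\alpha_1$ and $\alpha_2$, put
$$
g_L=\lambda\Big(1-\frac{y_1}{\alpha_1}-\frac{y_2}{\alpha_2}\Big),\qquad\theta_L=(g_L)_*\big(2\,dy|_\Delta\big)+v\,\delta_0.
$$
Here $\lambda>0$ is determined by $2\int_\Delta|g_L|\,dy=1$, and $\delta_0$ is the unit mass at $0$.

\begin{proposition}
\label{proposition:limit}
Let $L_r\in U$ be rational classes that converge to $L\in U$. Take divisorial filtrations of $(S,L_r)$ with $J=1$, whose Mabuchi invariants $M_r$ satisfy $\limsup M_r\leqslant2(\kappa-\nu)$, where $\kappa$ and $\nu$ are computed at $L$. Then $M_r\to2(\kappa-\nu)$, and the Duistermaat--Heckman measures converge to $\theta_L$.
\end{proposition}

\begin{proof}
Complete each $L_r$ to a rational admissible tuple, so that these tuples converge to the balanced tuple of $L$. Proposition~\ref{proposition:cut} and Lemma~\ref{lemma:hexagon} give $\Omega_r$, $G_r$ and affine functions $g_r$ with
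$$
\frac{M_r}{2}-(\kappa_r-\nu_r)\geqslant\Lambda_r(g_r)+\int_{\Delta_r}|g_r-G_r|\,dy+c\int_{\Omega_r\cap T_r}|G_r|\,dy.
$$
The concave functions $G_r$ satisfy $2\int_{\Omega_r}|G_r|\,dy=1$. So their supporting functions $g_r$ at $o$ are bounded. The limit hexagon is balanced, so $\Lambda_r(g_r)\to0$. Hence $M_r\to2(\kappa-\nu)$, and both integrals tend to $0$.

Along a subsequence, $g_r\to g$, $\Omega_r\to\Omega$, and $G_r$ converges locally uniformly to a concave function $G$ on the interior of $\Omega$. This function equals $g$ inside $\Delta$ and $0$ inside $\Omega\cap T$. The latter set has positive area, so the relative interior of the cut lies in the interior of $\Omega$. As $G$ is continuous there, $g$ vanishes on the cut. Moreover, $g\leqslant0$ on $\Delta$ and $2\int_\Delta|g|\,dy=1$. So $g=g_L$, and the measures converge to $\theta_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(1) and (2)]
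Let $L\in U$, and take a test configuration with $J>0$ and $M\leqslant2(\kappa-\nu)J$. Approximate it as in Lemma~\ref{lemma:approximation}, scaling the classes so that the coefficient of $H$ stays equal to $1$. Pass to the filtrations of Example~\ref{example:TC}, and rescale them to have $J=1$. By Proposition~\ref{proposition:limit}, we have $M=2(\kappa-\nu)J$, and some dilation of $\theta_L$ has rational slopes.

We claim that this forces $u=\alpha_2/\alpha_1\in(0,1)$ to be rational. Up to an affine change of variable, $g_L$ is the function $s=uy_1+y_2$. Its minimum on $\Delta$ is attained along the cut, and near this value the density of $s_*(dy)$ is $s/u$. Its maximum $s_{\max}$ is attained only at the vertex $(m_2,1-m_2)$, where the sides have directions $(-1,0)$ and $(1,-1)$. Near this value the density is
$$
\frac{s_{\max}-s}{u(1-u)}.
$$
The ratio of the two slopes is $u-1$, and it does not change under dilations. So $u\in\QQ$.

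We have shown that
$$
\DF\geqslant M\geqslant2(\kappa-\nu)J
$$
whenever $J>0$, and that the second inequality is strict if $u\notin\QQ$. The case $J=0$ follows by approximation. Now apply Lemma~\ref{lemma:construction} to admissible tuples with the same $L$ and with rational $\alpha_2/\alpha_1$ that converge to the balanced tuple. Then $\DF/J\to2(\kappa-\nu)$. If $u\in\QQ$, the balanced tuple itself attains this value. This proves (1), and the statement about $K$-stability in (2).

If $\kappa>\nu$, then $L$ is uniformly $K$-stable, so it contains a cscK metric. If $\kappa\leqslant\nu$, then by (3) the class $L$ is a limit of rational classes with $\kappa<\nu$. By Lemma~\ref{lemma:construction}, these are destabilized by rational $p$-ample test configurations, so they contain no cscK metrics. Since existence is an open condition, $L$ contains none either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:valuative}]
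Fix $L\in W$. We claim that there are $\delta>0$ and a neighbourhood of $L$ in $U$ on which $\beta\geqslant\delta j$ for all rational classes and all prime divisors over $S$. Suppose not. Then there are rational classes $L_r\to L$ and divisors $F_r$ with $\beta_{L_r}(F_r)<j_{L_r}(F_r)/r$. Rescale the filtrations of Example~\ref{example:divisor} to have $J=1$. By Proposition~\ref{proposition:limit}, their measures converge to $\theta_L$, which has an atom of mass $v>0$.

On the other hand, the measure of a divisor $F$ has no atoms, and its density $2P_t\cdot F$ is concave on its support. Indeed, $P_t\cdot F$ is the width of an Okounkov polygon \cite[\S6.2]{LM}. When $J=1$, the support has length at least $1/L_r^2$, so the density is at most $2(L_r^2)^2$. A limit of such measures has no atoms. This contradiction proves the claim.

By Theorem~\ref{theorem:main}, the inequality $\kappa<\nu$ defines a non-empty open subset of this neighbourhood, and its classes are $K$-unstable. We take the cone over it. The last assertion of the theorem follows from Example~\ref{example:divisor}, rational approximation of $\LL$, and $\DF\geqslant M$.
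\end{proof}

\appendix

\section{Rational points of the wall}
\label{section:rational}

\begin{lemma}
If $L\in W$ is rational, then so are $\alpha_1$ and $\alpha_2$. Hence a rational class in $U$ contains a cscK metric if and only if it is $K$-stable.
\end{lemma}

\begin{proof}
The number $\kappa=\nu$ is rational. Put $\xi=1-\kappa\alpha_1$ and $\eta=1-\kappa\alpha_2$, so that $0<\xi,\eta<1$. The equations $\Lambda(1)=\Lambda(y_1)=\Lambda(y_2)=0$ show that
$$
\alpha_1+\alpha_2-\kappa\alpha_1\alpha_2,\qquad\alpha_1^2(3-2\kappa\alpha_2),\qquad\alpha_2^2(3-2\kappa\alpha_1)
$$
are rational. Hence so are
$$
r=\xi\eta,\qquad\xi^2-2(1-r)\xi+2\eta,\qquad\eta^2-2(1-r)\eta+2\xi.
$$
Suppose that an automorphism of $\mathbb{C}$ takes $(\xi,\eta)$ to a different pair $(\xi',\eta')$. Since $r\neq0$, we have $\xi'\neq\xi$ and $\eta'\neq\eta$. Put $s=\xi\xi'/r$. Comparing the three rational numbers with their images, we get
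$$
\xi+\xi'=2(1-r)+\frac2s,\qquad\eta+\eta'=2(1-r)+2s,\qquad\xi+\xi'=s(\eta+\eta').
$$
So $(s-1)\big((s+1)^2-rs\big)=0$. If $s=1$, then $\xi'=\eta$ and $\xi+\eta=4-2\xi\eta$, which is impossible. If $rs=(s+1)^2$, then $\xi+\xi'=-2(s+1)$ and $\xi\xi'=(s+1)^2$. This gives $\xi=\xi'$, a contradiction.
\end{proof}

\end{document}
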